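\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{notation}[equation]{Notation}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}
\newtheorem{assump}[equation]{Assumption}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[A sharp threshold for Langevin dynamics]{A sharp growth threshold and dimension-free convergence estimates for Langevin dynamics with singular potentials}
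\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Langevin dynamics, hypocoercivity, Poincar\'e inequality, singular potentials, Helffer--Nier conjecture}
\subjclass{Primary 60J60, 35Q84; Secondary 35B40, 47D06}

\begin{abstract}
We prove that Langevin dynamics converges exponentially in $L^2$ if and only if its invariant measure satisfies a Poincar\'e inequality, provided the trace norm of $\nabla^2U$ is at most $\theta|\nabla U|^2+C$ with $\theta<1$. The potential $U$ may be singular, and the rate is explicit and dimension-free. For each $\theta>1$ the equivalence fails in all large dimensions. The counterexamples also disprove the Helffer--Nier conjecture for smooth potentials. In dimension one we give a necessary and sufficient condition for exponential convergence, with no growth hypothesis.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper asks to what extent the Poincar\'e inequality for the Boltzmann--Gibbs measure governs the convergence of second-order Langevin dynamics. For the overdamped dynamics, the inequality is equivalent to exponential convergence in $L^2$. Our main result is that the same is true for the second-order dynamics up to a precise threshold on the growth of the Hessian of the potential $U$, and that it is false beyond this threshold. Below the threshold we obtain a rate of order $\gamma m/(\gamma^2+m+\kappa)$, where $\gamma$ is the friction, $m$ is the Poincar\'e constant and $\kappa$ is a constant in the growth condition.

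The classical results of Villani~\cite{Vil} and of Dolbeault, Mouhot and Schmeiser~\cite{DMS} assume a Poincar\'e inequality together with $|\nabla^2U|\le C(1+|\nabla U|)$, which excludes singularities. Singular potentials were studied by Conrad and Grothaus~\cite{CG} and by Herzog and Mattingly~\cite{HM}. Baudoin, Gordina and Herzog~\cite{BGH} then proved contraction in a weighted $H^1$ norm, at an explicit rate. At unit temperature on $\RR^d$, their hypotheses are
\begin{equation}\label{eq:BGH}
|\nabla^2U|\le\frac{1}{16d}|\nabla U|^2+\kappa,\qquad
cU^{2-2/\eta_\infty}-C\le|\nabla U|^2\le CU^{2+2/\eta_0}+C .
\end{equation}
Their rate depends on $d$, on all of these constants and on a local Poincar\'e constant. They presented the result as a step towards the equivalence of exponential convergence and the Poincar\'e inequality.

Later work has mostly been set in unweighted $L^2$. Camrud, Herzog, Stoltz and Gordina~\cite{CHSG} obtained a rate $\bar\lambda(U)\min\{\gamma,\gamma^{-1}\}$ when $|\nabla U|\to\infty$ and $|\nabla^2U|\le\varepsilon|\nabla U|^2+C_\varepsilon$ for every $\varepsilon>0$, and remarked that one small $\varepsilon$ is enough. When $\nabla^2U\ge-K$, Cao, Lu and Wang~\cite{CLW} found the dimension-free rate $\gamma m/(\gamma^2+m+K)$, up to a universal factor. See Fan, Li and Lu~\cite{FLL} for a short proof, and \cite{AAMN,BFLS,BS,EL} for related methods. A lower bound on the Hessian fails for repulsive singular interactions between particles in two or more dimensions.

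We extend the dimension-free rate to singular potentials. In \eqref{eq:BGH}, this replaces $1/16$ by any $\theta<1$ and the second condition by the Poincar\'e inequality, which is necessary. We then show that the equivalence considered in \cite{BGH} is false in general, in every dimension, and we find the correct criterion when $d=1$. The counterexamples also bear on a conjecture of Helffer and Nier~\cite[Conjecture 1.2]{HN}: for a smooth potential, the Fokker--Planck operator has compact resolvent if and only if the Witten Laplacian does. Many special cases have been proved (see \cite{Li,ABL}), but we know of no earlier counterexample.

Section~\ref{sec:main} contains the statements and examples. Section~\ref{sec:static} reduces convergence to a time-independent inequality. Sections~\ref{sec:weight} and~\ref{sec:flow} prove the main theorem, Section~\ref{sec:horn} constructs the counterexamples, and Section~\ref{sec:one} treats dimension one. The computations for particle systems are in the Appendix.

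\section{Mathematical setting, main results and examples}\label{sec:main}

\subsection{Setting and basic assumptions}
For $\gamma>0$ and a standard Brownian motion $B$ in $\RR^d$, consider
\begin{equation}\label{eq:sde}
dx=v\,dt,\qquad dv=-\gamma v\,dt-\nabla U(x)\,dt+\sqrt{2\gamma}\,dB .
\end{equation}
A general temperature $T$ is reduced to this case by passing to $x/\sqrt T$, $v/\sqrt T$ and $U/T$. The following assumption is in force throughout.

\begin{assump}[Basic structure]\label{as:1}
The set $\OO\subseteq\RR^d$ is open and connected, $U\in C^\infty(\OO;[0,\infty))$, each set $\{U\le n\}$ is a compact subset of $\OO$, and $\int_\OO e^{-U}dx<\infty$.
\end{assump}

Let $\XX=\OO\times\RR^d$ and $H=|v|^2/2+U$. Equation \eqref{eq:sde} has global solutions in $\XX$, and the probability measure $\mu\propto e^{-H}dx\,dv$ is invariant \cite[Section 2.2]{BGH}. We write $\nu$ for its $x$-marginal and $P_t$ for the Markov semigroup on $L^2(\mu)$.

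\begin{notation}
The norm and inner product of $L^2(\mu)$ are $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$, and $L^2_0$ is the subspace of mean zero functions. For matrices, $|\cdot|$, $|\cdot|_1$ and $|\cdot|_2$ are the operator, trace and Hilbert--Schmidt norms. The average in $v$ is $\Pi$. We set $\nabla^*X=X\cdot\nabla U-\dv_xX$ and $\nabla_v^*X=v\cdot X-\dv_vX$, so that the generator is
\[
L=A-\gamma\nabla_v^*\nabla_v,\qquad A=v\cdot\nabla_x-\nabla U\cdot\nabla_v .
\]
We fix a smooth nonincreasing $\chi$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$.
\end{notation}

\begin{definition}
The dynamics \emph{converges exponentially} if, for some $M\ge1$ and $\lambda>0$,
\begin{equation}\label{eq:conv}
\|P_tf\|\le Me^{-\lambda t}\|f\|\qquad\text{for all }f\in L^2_0,\ t\ge0 .
\end{equation}
The \emph{Poincar\'e inequality} holds with constant $m>0$ if $m\Var_\nu f\le\int|\nabla f|^2d\nu$ for all bounded $f\in C^1(\OO)$.
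\end{definition}

\begin{assump}[Growth condition]\label{as:2}
There are $\theta\in(0,1)$, $R>0$ and $\kappa\in(0,R^2]$ such that
\[
|\nabla^2U|_1\le\theta\,(|\nabla U|^2+R^2),\qquad |\nabla^2U|\le\kappa\,(1+|\nabla U|^2/R^2)\qquad\text{on }\OO .
\]
\end{assump}

\subsection{Explanation of the assumptions}
Only the first inequality in Assumption~\ref{as:2} is a restriction, since it implies the second with $\kappa=\theta R^2$. We keep $\kappa$ because it is often much smaller. The assumption holds under the growth conditions of \cite{Vil,DMS,BGH,CHSG} quoted above. It gives $\Delta U\le\theta(|\nabla U|^2+R^2)$. Hence, if also $|\nabla U|\to\infty$ as $U\to\infty$, the Poincar\'e inequality follows from the usual Lyapunov argument \cite{BBCG}.

\subsection{The main results}

\begin{theorem}\label{thm:main}
Under Assumption~\ref{as:2}, the dynamics converges exponentially if and only if the Poincar\'e inequality holds. If it holds with constant $m$, then \eqref{eq:conv} holds with
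\begin{equation}\label{eq:rate}
M=e^{\pi/2},\qquad\lambda=\frac{(1-\theta)^4}{576}\cdot\frac{\gamma m}{\gamma^2+m+\kappa}.
\end{equation}
\end{theorem}

Taking $R^2=d\kappa/\theta$ gives the form which compares directly with \eqref{eq:BGH}.

\begin{corollary}
The conclusions of Theorem~\ref{thm:main} hold if $|\nabla^2U|\le\frac{\theta}{d}|\nabla U|^2+\kappa$ for some $\theta\in(0,1)$ and $\kappa>0$.
\end{corollary}

\begin{remark}
For any potential, \eqref{eq:conv} forces $\lambda\le4\log(2M)\min\{\gamma,m/\gamma\}$, where $m$ is the best Poincar\'e constant (Corollary~\ref{cor:nec}). So for $\gamma^2\ge\kappa$ the rate \eqref{eq:rate} is optimal up to a factor depending only on $\theta$.
\end{remark}

Theorem~\ref{thm:main} rests on the following criterion, which needs no growth condition. For $\OO=\RR^d$ and $a\equiv1$ it gives the rate of \cite{CLW,FLL}.

\begin{theorem}\label{thm:weight}
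Suppose that $a\in C^\infty(\OO;(0,1])$, $K\ge0$ and $m_a>0$ satisfy:
\begin{enumerate}
\item[(i)] $a\nabla^2U\ge-K$ and $|\nabla\sqrt a|^2\le K$;
\item[(ii)] $a|\nabla\varrho|^2$ is bounded for some smooth $\varrho\ge0$ on $\OO$ with compact sublevel sets;
\item[(iii)] $m_a\Var_\nu\phi\le\int a|\nabla\phi|^2d\nu$ for all $\phi\in C_c^\infty(\OO)$.
\end{enumerate}
Then \eqref{eq:conv} holds with $M=e^{\pi/2}$ and $\lambda=\dfrac{\gamma m_a}{9(\gamma^2+m_a+K)}$.
\end{theorem}

The next result shows that the threshold $\theta<1$ cannot be raised.

\begin{theorem}\label{thm:counter}
Let $d\ge2$, and choose either of the bounds
\[
\textup{(a)}\quad|\nabla^2U|_1\le\Big(1+\frac{11}{\sqrt{d-1}}\Big)|\nabla U|^2+C,\qquad
\textup{(b)}\quad|\nabla^2U|\le\frac{8}{d-1}|\nabla U|^2+C .
\]
There is a potential on $\OO=\RR^d$ which satisfies Assumption~\ref{as:1}, the chosen bound, and the following properties for every $\gamma>0$.
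\begin{enumerate}
\item[(i)] $cU-C\le|\nabla U|^2\le C(1+U)^{30}$, and all derivatives of $U$ grow at most polynomially.
\item[(ii)] $H^1(\nu)$ embeds compactly in $L^2(\nu)$. In particular, the Poincar\'e inequality holds.
\item[(iii)] There are times $t_k\to\infty$ such that every $\phi\in C_c^\infty(\XX)$ with $\mu(\phi)\ne0$ satisfies
\[
\|P_{t_k}\phi-\mu(\phi)\|_{L^1(\mu)}\ge\exp(-t_k^{3/4})\qquad\text{for all large }k .
\]
\item[(iv)] The resolvent of $L$ is not compact.
\end{enumerate}
\end{theorem}

\begin{remark}
Property (iii) also excludes the weighted $H^1$ estimate of \cite{BGH}, for any integrable weight $W\ge1$ and any rate. By (b) and (i), their theorem therefore becomes false when $1/(16d)$ in \eqref{eq:BGH} is replaced by $8/(d-1)$. The operators $\nabla^*\nabla$ and $-L$ are unitarily equivalent to the Witten Laplacian and the Fokker--Planck operator of \cite{HN}. Thus (ii) and (iv) disprove the Helffer--Nier conjecture for smooth potentials. Our potentials are not polynomials, and we make no claim about that case.
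\end{remark}

In dimension one the growth condition can be dropped altogether.

\begin{theorem}\label{thm:one}
Let $d=1$. The dynamics converges exponentially if and only if there is a constant $C$ such that, for all $x<y$ in $\OO$ and $I=(x,y)$,
\begin{equation}\label{eq:iso}
\nu(I)\,(1-\nu(I))\le C\min\{y-x,1\}\,\big(e^{-U(x)}+e^{-U(y)}\big).
\end{equation}
\end{theorem}

\begin{remark}
We do not settle the endpoint $\theta=1$. For fixed $d\ge2$ we only locate the threshold between $1$ and $1+11/\sqrt{d-1}$. Our convergence estimates are in $L^2(\mu)$, as in \cite{CHSG,CLW}, and we do not prove a weighted $H^1$ version.
\end{remark}

In the next two examples $x=(x_1,\dots,x_N)\in(\RR^k)^N$, $k\ge2$ and $r_{ij}=|x_i-x_j|$.

\begin{example}\label{ex:riesz}
Let $U=|x|^2/2+\sum_{i<j}r_{ij}^{-b}$ with $b>0$. Assumption~\ref{as:2} holds with $\theta=1/2$ and $\kappa=R^2=C_{b,k}N^{3+6/b}$, and the Poincar\'e inequality holds with some $m=m_N$. The rate is therefore at least $c_{b,k}\gamma m/(\gamma^2+m+N^{3+6/b})$. The growth constant obtained in \cite{BGH} for this system is of order at least $N^{10+16/b}$. We do not estimate $m_N$.
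\end{example}

\begin{example}\label{ex:log}
Let $U=|x|^2/2-\beta\sum_{i<j}\log r_{ij}+\mathrm{const}$. Condition \eqref{eq:BGH} requires $\beta$ to be large, and the condition of \cite{CHSG} fails. Theorem~\ref{thm:weight} gives exponential convergence in $L^2(\mu)$ for every $\beta>0$. For convergence in total variation of Coulomb systems, see Lu and Mattingly~\cite{LM}.
\end{example}

\begin{example}
Let $d=1$ and $U=x^2+\sum_{k\ge1}k^2\varphi(e^{3k^2}(x-k))$, where $\varphi\in C_c^\infty((-1,1);[0,1])$ and $\varphi(0)=1$. The spikes decrease $\int_x^\infty e^{-U}$ and add a bounded amount to $\int_0^xe^U$. So the Poincar\'e inequality holds by Muckenhoupt's criterion \cite{Mu}. For $I=(k,k+1)$, the left side of \eqref{eq:iso} is at least $ce^{-k^2}/k$ and the right side is at most $2Ce^{-2k^2}$. The dynamics does not converge exponentially.
\end{example}

\section{A static inequality and slow observables}\label{sec:static}

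We begin with a standard fact, whose proof follows \cite[Proposition 5.5]{HN}.

\begin{lemma}\label{lem:core}
$C_c^\infty(\XX)$ is a core for $L$. Moreover, $-\operatorname{Re}\langle Lh,h\rangle=\gamma\|\nabla_vh\|^2$ for $h\in D(L)$.
\end{lemma}

\begin{proof}
By It\^o's formula $C_c^\infty(\XX)\subset D(L)$, so we must show that $(1-L)C_c^\infty(\XX)$ is dense. A real $g$ orthogonal to this space solves $(1+A+\gamma\nabla_v^*\nabla_v)g=0$, and is smooth by H\"ormander's theorem. Let $\chi_j=\chi(H/j)$, so that $A\chi_j=0$ and $|\nabla_v\chi_j|^2\le C/j$. Testing against $\chi_j^2g$ gives
\[
\|\chi_jg\|^2+\gamma\|\nabla_v(\chi_jg)\|^2=\gamma\|g\nabla_v\chi_j\|^2\longrightarrow0 .
\]
Hence $g=0$. The identity for $h$ holds on the core and extends by closure.
\end{proof}

Consider the singular value gap (see \cite{EL})
\[
s=\inf\{\|Lf\|:\ f\in C_c^\infty(\XX;\RR),\ \Var_\mu f=1\}.
\]
By Lemma~\ref{lem:core}, $\|Lf\|\ge s\|f\|$ for all complex $f\in D(L)\cap L^2_0$. We use the following theorem of Wei~\cite[Theorem 1.3]{Wei}, as do Eberle and L\"orler~\cite{EL}. If $G$ generates a strongly continuous contraction semigroup on a complex Hilbert space, then $\|e^{tG}\|\le e^{\pi/2-t\Psi}$, where
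\[
\Psi=\inf\{\|(G-i\omega)f\|:\ f\in D(G),\ \|f\|=1,\ \omega\in\RR\}.
\]
The next proof combines velocity reversal with the Gaussian Poincar\'e inequality $\|f-\Pi f\|\le\|\nabla_vf\|$. Sun~\cite{Sun} bounds the resolvent in this way, using a pairing from \cite{HHS}.

\begin{proposition}\label{prop:static}
The estimate \eqref{eq:conv} holds with $M=e^{\pi/2}$ and $\lambda=\min\{s/3,\gamma/4\}$.
\end{proposition}

\begin{proof}
Let $\mathcal Jf(x,v)=f(x,-v)$. Since $\mathcal JL\mathcal J$ is the formal adjoint of $L$, the number $\langle Lf,\mathcal Jf\rangle$ is real for $f$ in the core, and hence for $f\in D(L)$. Take $f\in D(L)\cap L^2_0$ with $\|f\|=1$, put $g=(L-i\omega)f$, and suppose that $\|g\|\le\gamma/4$. The part $f_o$ of $f$ which is odd in $v$ satisfies
\[
\|f_o\|^2\le\|f-\Pi f\|^2\le\|\nabla_vf\|^2\le\|g\|/\gamma\le1/4 .
\]
Thus $\langle f,\mathcal Jf\rangle=1-2\|f_o\|^2\ge1/2$. The imaginary part of $\langle g,\mathcal Jf\rangle$ then gives $|\omega|\le2\|g\|$, so $s\le\|Lf\|\le3\|g\|$. Now apply Wei's theorem on $L^2_0$.
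\end{proof}

All of our negative results come from the next lemma.

\begin{lemma}\label{lem:slow}
Let $f$ be real, bounded and locally Lipschitz, with $Af,\nabla_vf\in L^2(\mu)$. Then
\[
\|P_tf-f\|^2\le t\,\DD(f),\qquad\text{where}\quad\DD(f)=2\|f\|_\infty\|Af\|_{L^1(\mu)}+\tfrac\gamma2\|\nabla_vf\|^2 .
\]
If $f$ depends only on $x$, the bound also holds with $\|\nabla f\|^2/(2\gamma)$ in place of $\DD(f)$.
\end{lemma}

\begin{proof}
Let $h_t=P_th_0$ with $h_0\in D(L)$ real. By Lemma~\ref{lem:core},
\[
\frac{d}{dt}\|h_t-f\|^2=-2\gamma\|\nabla_vh_t\|^2+2\gamma\langle\nabla_vh_t,\nabla_vf\rangle+2\langle h_t,Af\rangle
\le\frac\gamma2\|\nabla_vf\|^2+2\langle h_t,Af\rangle .
\]
Integrate in time, let $h_0\to f$ in $L^2(\mu)$, and use $\|P_tf\|_\infty\le\|f\|_\infty$. If $f=f(x)$, use instead $2\langle h_t,Af\rangle=2\langle\nabla_vh_t,\nabla f\rangle\le2\gamma\|\nabla_vh_t\|^2+\|\nabla f\|^2/(2\gamma)$.
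\end{proof}

\begin{corollary}\label{cor:nec}
Suppose that \eqref{eq:conv} holds. Then $\lambda\Var_\mu f\le4\log(2M)\DD(f)$ for $f$ as in Lemma~\ref{lem:slow}. The Poincar\'e inequality holds with $m=\gamma\lambda/(2\log(2M))$, and $\lambda\le4\gamma\log(2M)$.
\end{corollary}

\begin{proof}
At $t=\log(2M)/\lambda$ we have $\|P_tf-f\|^2\ge\frac14\Var_\mu f$. This gives the first two claims. For the third, take $f=\min\{H,j\}$ and let $j\to\infty$. Here $Af=0$, $\|\nabla_vf\|^2\le d$ and $\Var_\mu H\ge d/2$.
\end{proof}

\section{The weighted setting and reduction of the main result to a weighted Poincar\'e inequality}\label{sec:weight}

As in \cite{DMS,BFLS}, we test $Lf$ against $v\cdot X(x)$, where $X$ solves a divergence equation. There $X$ is a gradient. We take $X$ to be $a$ times a gradient, so that the weight absorbs the Hessian of $U$. Weighted Poincar\'e inequalities are known to be linked to the divergence equation on domains \cite{DMRT}, and a weighted log-Sobolev inequality is applied to Langevin dynamics in \cite{CGMZ}.

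\begin{lemma}\label{lem:div}
Assume the hypotheses of Theorem~\ref{thm:weight}, and let $f_0$ be smooth and bounded on $\OO$ with $\nu(f_0)=0$. There is a smooth vector field $X$, whose Jacobian has symmetric part $S$, such that
\[
\nabla^*X=f_0,\qquad\|X\|^2\le\frac{\|f_0\|^2}{m_a},\qquad\int|S|_2^2\,d\nu\le\Big(1+\frac{3K}{m_a}\Big)\|f_0\|^2 .
\]
\end{lemma}

\begin{proof}
By (iii), the functional $\nabla\phi\mapsto\int f_0\phi\,d\nu$, $\phi\in C_c^\infty(\OO)$, has norm at most $\|f_0\|/\sqrt{m_a}$ in $L^2(a\,d\nu)$. The Riesz theorem gives $Y$ in the closure of these gradients with
\[
\nabla^*(aY)=f_0,\qquad\int a|Y|^2d\nu\le\|f_0\|^2/m_a .
\]
Locally, $Y$ is the gradient of a weak solution of an elliptic equation with smooth coefficients. So $Y$ is smooth and its Jacobian is symmetric. Put $X=aY$. The bound on $\|X\|$ holds because $a\le1$.

For a smooth compactly supported field $Z$, integration by parts gives Bochner's identity
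\[
\|\nabla^*Z\|^2=\int\Big(|S_Z|_2^2-|W_Z|_2^2+Z\cdot\nabla^2U\,Z\Big)d\nu ,
\]
where $S_Z$ and $W_Z$ are the symmetric and antisymmetric parts of its Jacobian. Take $Z=\chi_jaY$ with $\chi_j=\chi(\varrho/j)$. By (ii), $\sqrt a|\nabla\chi_j|\le C/j$, so $\nabla^*Z=\chi_jf_0-a\nabla\chi_j\cdot Y$ tends to $f_0$ in $L^2(\nu)$. By (i),
\[
|W_Z|_2^2\le\tfrac12|\nabla(\chi_ja)|^2|Y|^2\le\tfrac12(2\sqrt K+C/j)^2a|Y|^2,\qquad Z\cdot\nabla^2U\,Z\ge-Ka|Y|^2 .
\]
Fatou's lemma yields $\int|S|_2^2d\nu\le\|f_0\|^2+3K\int a|Y|^2d\nu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weight}]
Let $f\in C_c^\infty(\XX;\RR)$ with $\Var_\mu f=1$. Apply Lemma~\ref{lem:div} to $f_0=\Pi f-\mu(f)$. Since $A(v\cdot X)=\nabla_v^*(Sv)-\nabla^*X$, integration by parts gives
\[
\|f_0\|^2=\langle f,\nabla^*X\rangle=\langle Lf,v\cdot X\rangle+\langle\nabla_vf,\,Sv+\gamma X\rangle .
\]
We have $\|v\cdot X\|=\|X\|$ and $\|Sv+\gamma X\|^2=\int|S|_2^2d\nu+\gamma^2\|X\|^2$. With $\Lambda=2+(3K+\gamma^2)/m_a$, it follows that
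\[
\|f_0\|\le m_a^{-1/2}\|Lf\|+\sqrt{\Lambda-1}\,\|\nabla_vf\| .
\]
Also $1\le\|f_0\|^2+\|\nabla_vf\|^2$ and $\gamma\|\nabla_vf\|^2=-\langle Lf,f-\mu(f)\rangle\le\|Lf\|$. Therefore
\[
1\le\frac{\|Lf\|}{\sqrt{m_a}}+\sqrt\Lambda\,\|\nabla_vf\|\le\frac{\|Lf\|}{\sqrt{m_a}}+\frac12+\frac{\Lambda}{2\gamma}\|Lf\| .
\]
Using $2/\sqrt{m_a}\le\gamma/m_a+1/\gamma$, we get $1/s\le3(\gamma^2+m_a+K)/(\gamma m_a)$. Proposition~\ref{prop:static} completes the proof.
\end{proof}

\section{The existence of a quantitative weighted Poincar\'e inequality}\label{sec:flow}

In this section Assumption~\ref{as:2} holds, and we set
\[
\delta=1-\theta,\qquad D=|\nabla U|^2+R^2,\qquad a=R^2/D,\qquad F=\nabla U/D .
\]
The field $F$ regularizes $\nabla U/|\nabla U|^2$, which appears in the Lyapunov functions of \cite{HM,BGH}. We use its flow to carry a test function out of the region where $a$ is small.

\begin{proposition}\label{prop:flow}
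If the Poincar\'e inequality holds with constant $m$, then condition \textup{(iii)} of Theorem~\ref{thm:weight} holds with $m_a=\delta^4m/64$.
\end{proposition}

\begin{proof}
\emph{Step 1: a bound on $m$.} With $\chi_j=\chi(U/j)$,
\[
\int\chi_j(|\nabla U|^2-\Delta U)\,d\nu=\int\nabla\chi_j\cdot\nabla U\,d\nu\le0 .
\]
Hence $\|\nabla U\|^2\le R^2/\delta$. The same cutoffs justify, for $\phi=r\arctan(x_1/r)$,
\[
\int\partial_1\phi\,d\nu=\int(\phi-\nu(\phi))\,\partial_1U\,d\nu\le m^{-1/2}\|\nabla U\| .
\]
Letting $r\to\infty$ gives $m\le R^2/\delta$.

\emph{Step 2: the flow.} The Jacobian of $F$ is $\nabla F=D^{-1}(I-2\nabla U\otimes\nabla U/D)\nabla^2U$, and the matrix in parentheses has operator norm at most $1$. Thus
\[
|\nabla F|_1\le\theta,\qquad F\cdot\nabla U=1-a,\qquad|F|^2\le a/R^2,\qquad|\nabla a|\le2\theta R^2|\nabla U|/D\le R .
\]
Let $\Phi_t$ be the flow of $-F$ and $J_t$ its Jacobian. The flow decreases $U$, so it is defined for all $t\ge0$. Writing $\alpha_t=\int_0^ta(\Phi_r)\,dr$, we have
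\begin{equation}\label{eq:descent}
U(x)-U(\Phi_tx)=t-\alpha_t(x).
\end{equation}
For a unit vector $\xi$, let $e=J_t\xi/|J_t\xi|$. Since $I-2e\otimes e$ is orthogonal,
\[
\frac{d}{dt}\log\frac{|J_t\xi|^2}{\det J_t}=\tr\big(\nabla F(\Phi_t)\,(I-2e\otimes e)\big)\le\theta .
\]
This is where the trace norm enters. It follows that $|J_t|^2\le e^{\theta t}\det J_t$. Similarly $1\le e^{\theta t}\det J_t$ and $|J_t|\le e^{\theta t}$.

For functions $\phi$ and vector fields $Z$, define
\[
Q_t\phi=e^{-\alpha_t}\,\phi\circ\Phi_t,\qquad\vec Q_tZ=e^{-\alpha_t}J_t^{\mathsf T}\,(Z\circ\Phi_t).
\]
By \eqref{eq:descent}, $e^{-2\alpha_t}e^{-U}\le e^{-t}e^{-U\circ\Phi_t}$. As $\Phi_t$ is injective, a change of variables gives
\begin{equation}\label{eq:Q}
\|Q_t\phi\|\le e^{-\delta t/2}\|\phi\|,\qquad\|\vec Q_tZ\|\le e^{-\delta t/2}\|Z\| .
\end{equation}

\emph{Step 3: splitting a test function.} Let $f\in C_c^\infty(\OO)$ and $\mathcal E^2=\int a|\nabla f|^2d\nu$. Put
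\[
g=\int_0^\infty Q_t(af)\,dt,\qquad h=f-g .
\]
Then $|g|\le\|f\|_\infty$. Since $e^{-\alpha_t}\le e^{U-t}$, $|J_t|\le e^{\theta t}$ and $\nabla a$ is bounded, we may differentiate under the integral, and $g\in C^1(\OO)$. Integrating $\partial_tQ_tf=-Q_t(af+F\cdot\nabla f)$ shows that $h=\int_0^\infty Q_t(F\cdot\nabla f)\,dt$. So by \eqref{eq:Q},
\[
\|h\|\le\frac{2\mathcal E}{\delta R}.
\]
Next,
\[
\nabla Q_t(af)=\vec Q_t\nabla(af)-Q_t(af)\int_0^tJ_r^{\mathsf T}\nabla a(\Phi_r)\,dr .
\]
Integrate in $t$, and use Fubini's theorem with $\int_r^\infty Q_t(af)\,dt=Q_rg$. This gives
\[
\nabla g=\int_0^\infty\vec Q_t\big(\nabla(af)-g\nabla a\big)dt=\int_0^\infty\vec Q_t\big(a\nabla f+h\nabla a\big)dt .
\]
Hence $\|\nabla g\|\le\frac2\delta(\mathcal E+R\|h\|)\le6\delta^{-2}\mathcal E$. Finally, by the Poincar\'e inequality for $g$ and Step 1,
\[
(\Var_\nu f)^{1/2}\le\|h\|+m^{-1/2}\|\nabla g\|\le8\delta^{-2}m^{-1/2}\mathcal E .\qedhere
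\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The Poincar\'e inequality is necessary by Corollary~\ref{cor:nec}. Conversely, Assumption~\ref{as:2} gives $a|\nabla^2U|\le\kappa$ and
\[
|\nabla\sqrt a|=RD^{-3/2}|\nabla^2U\,\nabla U|\le\kappa/R\le\sqrt\kappa .
\]
Also $a|\nabla U|^2\le R^2$. So Theorem~\ref{thm:weight} applies with $K=\kappa$, $\varrho=U$ and $m_a=\delta^4m/64$, and \eqref{eq:rate} follows.
\end{proof}

\section{Failure of convergence beyond the threshold}\label{sec:horn}

We prove Theorem~\ref{thm:counter}. The potential is a rising channel which repeatedly narrows to a neck and then widens into a cone. In each cone the widening exactly offsets the rise of the potential. A particle in a cone can return only by losing much energy or by finding the neck, and both take a long time. Constants in this section may depend on $d$ and $\gamma$.

\subsection{The potential}
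Let $n=d-1$. Take $\tau=n^{-1/4}$ in case (a) and $\tau=n^{-1/2}$ in case (b). Fix a smooth even probability density $\varphi$ with compact support and $\|\varphi'\|_{L^1}\le1/n$. For a large $E_0$, let $E_k=2^kE_0$ and
\[
\tilde\ell(u)=\min\Big\{-\tfrac12\log\max\{u/E_0,1\},\ \inf_{k\ge1}\big(|u-E_k|/n-14\log E_k\big)\Big\},\qquad\ell=\tilde\ell*\varphi .
\]
The $k$th term in the infimum matters only where $|u-E_k|\le14n\log E_k$, and these intervals are disjoint. Since $\tilde\ell$ is $1/n$-Lipschitz, the function $\ell\le0$ has the following properties:
\begin{itemize}
\item $\ell=0$ on $(-\infty,2]$, $|\ell'|\le1/n$, $|\ell''|\le1/n^2$, and all higher derivatives are bounded;
\item $cu^{-14}\le e^{\ell(u)}\le Cu^{-1/2}$ and $\int_1^ue^{\ell}\ge c\sqrt u-C$ for $u\ge1$;
\item for large $k$, $\ell(u)=(u-E_k)/n-14\log E_k$ whenever $n\log E_k\le u-E_k\le12n\log E_k$.
\end{itemize}
Let $u=u(z)\ge0$ be smooth and even, with $u\le2$ on $[-1,1]$, $u(1)=1$, and $u'=n\tau e^{-\ell(u)}$ on $[1,\infty)$. By the second property, $u$ is globally defined and $u\le C(1+z^2)$. Put $\sigma=e^{\ell(u)}\le1$ and
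\[
U(y,z)=u(z)+\frac{|y|^2}{2\sigma(z)^2},\qquad(y,z)\in\RR^n\times\RR .
\]
Assumption~\ref{as:1} holds, and all derivatives of $U$ grow at most polynomially. Write $\xi=y/\sigma$ and $\eta=|\xi|$. Under $\mu$, the vector $(\xi,v)$ is standard Gaussian and independent of $z$, and $z$ has density proportional to $e^{-u}\sigma^n$.

\subsection{The growth bounds}
On $|z|\le1$ we have $U=u(z)+|y|^2/2$, and all the growth bounds are immediate. By symmetry we may assume $z\ge1$. There $u'=n\tau/\sigma$, $|\sigma'|\le\tau$ and $|\sigma\sigma''|\le\tau^2$. Direct computation gives
\[
G:=\sigma^2|\nabla U|^2=\eta^2+(n\tau-\sigma'\eta^2)^2,\qquad
\sigma^2\nabla^2U=\begin{pmatrix}I&-2\sigma'\xi\\-2\sigma'\xi^{\mathsf T}&(3\sigma'^2-\sigma\sigma'')\eta^2-n\tau\sigma'\end{pmatrix}.
\]
Clearly $G\ge\eta^2$. Also $G\ge\eta^2+\tau^2(n-\eta^2)_+^2\ge n-1/(4\tau^2)\ge3n/4$, and so $\eta\le2G/\sqrt{3n}$. In case (a),
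\[
\sigma^2|\nabla^2U|_1\le n+n\tau^2+4\tau\eta+4\tau^2\eta^2
\le\Big(\frac{n+\sqrt n}{n-\sqrt n/4}+\frac{8}{\sqrt{3n}}+\frac4{\sqrt n}\Big)G\le\Big(1+\frac{11}{\sqrt n}\Big)G .
\]
In case (b),
\[
\sigma^2|\nabla^2U|\le1+\frac{4\eta^2}n+\frac{2\eta}{\sqrt n}\le\Big(\frac43+4+\frac4{\sqrt3}\Big)\frac Gn\le\frac{8G}n .
\]
Property (i) follows from $c(1+\eta^2)\le G\le C(1+\eta^4)$ and $cu\le\sigma^{-2}\le Cu^{28}$.

\subsection{The compact embedding}
Let $\phi\in C_c^\infty(\RR^d)$. For any smooth field $X$,
\begin{equation}\label{eq:ibp}
\int\phi^2\,\nabla^*X\,d\nu=2\int\phi\,X\cdot\nabla\phi\,d\nu .
\end{equation}
The choice $X=(y/\sigma^2,0)$ has $\nabla^*X=(\eta^2-n)/\sigma^2$, and gives
\[
\|\phi\eta/\sigma\|^2\le2n\|\phi/\sigma\|^2+4\|\nabla\phi\|^2 .
\]
Next take $X=\psi(z)(\sigma'\xi,1)$, with $\psi$ smooth, odd and equal to $1/\sigma$ for $z\ge1$. Then $\nabla^*X=\psi(u'-n\sigma'/\sigma)-\psi'$. This is bounded for $|z|\le1$, and for $z\ge1$ it equals $(n\tau-(n-1)\sigma')/\sigma^2\ge\tau/\sigma^2$. It is even in $z$, and $|X|\le C(1+\eta)/\sigma$. Hence
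\[
\tau\|\phi/\sigma\|^2\le C\|\phi\|^2+C\|\nabla\phi\|\,\|\phi(1+\eta)/\sigma\| .
\]
The two inequalities give $\|\phi(1+\eta)/\sigma\|\le C(\|\phi\|+\|\nabla\phi\|)$. Since $(1+\eta)/\sigma\to\infty$ at infinity and $C_c^\infty(\RR^d)$ is dense in $H^1(\nu)$, Rellich's theorem yields (ii).

\subsection{The traps}
Fix a large $k$ and write $E=E_k$. For $2\le j\le13$, define $z_j>1$ by $u(z_j)=E+(14-j)n\log E$, so that $\sigma(z_j)=E^{-j}$. On $[z_{13},z_2]$ we have $\sigma'=\tau$, and the density of $z$ is the constant $p=ce^{-E}E^{-14n}$. Let $\zeta(z)$ be $0$ for $z\le z_{13}$, $1$ for $z\ge z_{12}$, and linear in between. Define
\[
f=\zeta(z)\,\min\{(H-u(z_4))_+,\,1\}.
\]
Let $z_*>1$ satisfy $u(z_*)=u(z_4)+1$, so that $\sigma(z_*)\le eE^{-4}$. Then $f=0$ for $z\le z_{13}$, $f=1$ for $z\ge z_*$, and $|\nabla_vf|\le|v|$. Therefore
\[
\mu(f)\ge\|f\|^2\ge cpE^{-2},\qquad\mu(f(1-f))+\|\nabla_vf\|^2\le CpE^{-4}.
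\]
Since $AH=0$, we have $|Af|\le|v|\zeta'(z)$. Where $Af\ne0$,
\[
\tfrac12(|\xi|^2+|v|^2)=H-u(z)\ge u(z_4)-u(z_{12})=8n\log E .
\]
As $|v|\exp\big(\frac14(|\xi|^2+|v|^2)\big)$ is integrable, $\|Af\|_{L^1(\mu)}\le CpE^{-4}$. Thus $\DD(f)\le CE^{-2}\|f\|^2$.

Take $t=t_k=E^{3/2}$. By Lemma~\ref{lem:slow},
\[
\langle f,P_t(1-f)\rangle=\mu(f(1-f))+\langle f,f-P_tf\rangle\le CE^{-1/4}\mu(f).
\]
For large $k$ the supports of $\phi$ and $f$ are disjoint, so $|\phi|\le\|\phi\|_\infty(1-f)$. Consequently
\[
\|P_t\phi-\mu(\phi)\|_{L^1(\mu)}\ge|\langle f,P_t\phi-\mu(\phi)\rangle|\ge\big(|\mu(\phi)|-CE^{-1/4}\|\phi\|_\infty\big)\mu(f).
\]
Since $\mu(f)\ge e^{-2E}$ for large $k$ and $t^{3/4}=E^{9/8}$, this proves (iii).

Finally, the unit vectors $g_k=f/\|f\|$ tend weakly to $0$, and $\|P_tg_k-g_k\|^2\le CtE_k^{-2}$ for all $t$. So $\|(1-L)^{-1}g_k-g_k\|\to0$, and $(1-L)^{-1}$ is not compact. This proves (iv) and Theorem~\ref{thm:counter}.\qed

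\section{The case when $d=1$}\label{sec:one}

We prove Theorem~\ref{thm:one}. The proof is guided by the diffusion of energy on the tree of wells of $U$, which describes the small friction limit \cite{FW}, but it does not use that limit. Constants may depend on $U$ and $\gamma$.

\subsection{Necessity}
Assume \eqref{eq:conv}. Applying Corollary~\ref{cor:nec} to Lipschitz approximations of $\mathbf 1_I(x)$ gives \eqref{eq:iso} without the factor $\min\{y-x,1\}$. Since $\nu$ has bounded density, it remains to treat intervals with $\nu(I)\le1/2$.

Let $E=\min\{U(x),U(y)\}$, and let $J$ be a component of $I\cap\{U<E\}$. Then $U=E$ at both ends of $J$. So $f=\mathbf 1_J\min\{(E-H)_+,1\}$ is Lipschitz and $Af=0$. Moreover,
\[
\Var_\mu f\ge\tfrac12\|f\|^2\ge c\int_{J\cap\{U\le E-2\}}e^{-U}dx,\qquad\|\partial_vf\|^2\le Ce^{-E}\int_J\sqrt{E-U}\,dx .
\]
By Corollary~\ref{cor:nec},
\[
\int_Je^{E-U}dx\le e^2|J|+C\int_J\sqrt{E-U}\,dx\le C'|J|+\frac12\int_Je^{E-U}dx .
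\]
Summing over $J$, and using $e^{-U}\le e^{-E}$ on the rest of $I$, gives $\nu(I)\le C|I|e^{-E}$. This proves \eqref{eq:iso}.

\subsection{Sufficiency}
Assume \eqref{eq:iso}, and translate so that $0\in\OO$. Let $f\in C_c^\infty(\XX;\RR)$ and $\mathcal Q=\|Lf\|^2+\|\partial_vf\|^2$. We show that $\Var_\mu f\le C\mathcal Q$. Since $\gamma\|\partial_vf\|^2\le\|Lf\|(\Var_\mu f)^{1/2}$, this gives $s>0$, and Proposition~\ref{prop:static} applies.

\emph{Step 1: averages over energy bands.} Fix $0\le\varphi\in C_c^\infty((1,2))$ with integral $1$. For an integer $n$ and $U(x)\le n$, put $V_n=\sqrt{n+2-U}$ and
\[
F_n(x)=\int_0^\infty f\,\varphi(H-n)\,v\,dv,\qquad q_n(x)=\int_{B_n(x)}\big((Lf)^2+(\partial_vf)^2\big)e^{-H}dv ,
\]
where $B_n(x)=\{v>0:\ n+1<H<n+3\}$. On $B_n(x)$ we have $V_n\le v\le2V_n$, so its length is at most $2/V_n$. Both $F_n$ and $F_{n+1}$ are averages of $f$ over $B_n(x)$. Using $H$ as the variable of integration to differentiate, and then integrating by parts in $v$, we find
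\[
F_n'=\int_0^\infty Af\,\varphi(H-n)\,dv=\int_0^\infty\big(Lf\,\varphi+\gamma v\,\partial_vf\,(\varphi+\varphi')\big)dv ,
\]
with $\varphi$ and $\varphi'$ evaluated at $H-n$. The Cauchy--Schwarz inequality now gives
\[
V_n|F_{n+1}-F_n|^2+V_n^{-1}\big(|F_n'|^2+|F_{n+1}'|^2\big)\le Ce^nq_n .
\]
For an interval $J\subseteq\{U\le n\}$, let $S=\int_JV_n\,dx$ and $Q_n(J)=\int_Jq_n\,dx$. It follows that
\begin{equation}\label{eq:band}
(\operatorname{osc}_JF_n)^2\le CSe^nQ_n(J),\qquad\sup_J|F_{n+1}-F_n|^2\le C(S+S^{-1})e^nQ_n(J).
\end{equation}
We write $Q_n=\int_{\{U\le n\}}q_n\,dx$, and note that $\sum_nQ_n\le C\mathcal Q$.

Fix an integer $n_0>U(0)$. Let $n(x)$ be the least $n\ge n_0$ with $U(x)<n$. Let $N(x)$ be the least $n\ge n_0$ such that $x$ and $0$ lie in the same component of $\{U<n\}$. Since $n(x)-U(x)\le n_0$, the density defining $F_{n(x)}(x)$ is at most a constant times the Gaussian density. So by the Gaussian Poincar\'e inequality,
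\begin{equation}\label{eq:one1}
\int|f-F_{n(x)}(x)|^2d\mu\le C\mathcal Q .
\end{equation}

\emph{Step 2: climbing out of the wells.} Call a component $J$ of $\{U<n\}$ with $n\ge n_0$ and $0\notin J$ a \emph{well of level $n$}. Its complement contains one side of the origin, so \eqref{eq:iso} gives $\nu(J)\le C\min\{|J|,1\}e^{-n}$. Hence $|J|\le S\le\int_Je^{n+2-U}dx\le C$. By \eqref{eq:band},
\[
\sup_J|F_{n+1}-F_n|\le Cc_J,\qquad c_J^2:=e^nQ_n(J)/|J| .
\]
A point $x$ lies in a well of level $n$ exactly when $n(x)\le n<N(x)$. Thus
\[
|F_{N(x)}(x)-F_{n(x)}(x)|\le C\Sigma(x),\qquad\Sigma(x):=\sum_{J\ni x}c_J .
\]
The function $\Sigma$ is bounded, because each $q_n$ is bounded and $q_n=0$ for large $n$. Let $\Sigma_J$ be the sum of $c_{J'}$ over the wells $J'\supseteq J$. Then $\Sigma(x)^2\le2\sum_{J\ni x}c_J\Sigma_J$, and $\Sigma_J\le\Sigma$ on $J$. With $n$ denoting the level of $J$,
\[
\|\Sigma\|^2\le C\sum_Jc_J\Sigma_J|J|e^{-n}\le C\Big(\sum_JQ_n(J)\Big)^{1/2}\Big(\int\Sigma^2\sum_{n>U(x)}e^{-n}\,dx\Big)^{1/2}\le C\mathcal Q^{1/2}\|\Sigma\| .
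\]
Therefore
\begin{equation}\label{eq:one2}
\int|F_{N(x)}(x)-F_{n(x)}(x)|^2d\nu\le C\mathcal Q .
\end{equation}

\emph{Step 3: descending to the origin.} For $n\ge n_0$, let $x_n$ be the first positive point with $U=n$, and set $x_{n_0-1}=0$. Then $N(x)=n$ on $J_n=[x_{n-1},x_n)$. By \eqref{eq:iso}, $\nu(J_n)\le Ce^{-n}$, and so $\int_{J_n}V_n\,dx\le C$. The first bound in \eqref{eq:band} gives $(\operatorname{osc}_{J_n}F_n)^2\le Ce^nQ_n$.

Since $V_n\ge1$, there is an interval $[y,x_n]\subseteq[0,x_n]$ on which $V_n$ has integral $x_{n_0}$. The second bound in \eqref{eq:band} gives $|F_{n+1}(x_n)-F_n(x_n)|^2\le Ce^nQ_n$. Adding these estimates and using Young's convolution inequality,
\[
\int_{x\ge0}|F_{N(x)}(x)-F_{n_0}(0)|^2d\nu\le C\sum_{n\ge n_0}e^{-n}\Big(\sum_{j=n_0}^ne^{j/2}Q_j^{1/2}\Big)^2\le C\mathcal Q .
\]
The same argument applies to $x\le0$. Together with \eqref{eq:one1} and \eqref{eq:one2}, this gives $\|f-F_{n_0}(0)\|^2\le C\mathcal Q$ and proves Theorem~\ref{thm:one}.\qed

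\section*{Appendix}

Both particle examples use the field $\zeta=\nabla\sum_{i<j}r_{ij}$, an idea of Lu and Mattingly~\cite{LM}. Its $i$th component is $\sum_{j\ne i}(x_i-x_j)/r_{ij}$. Since the map $q\mapsto q/|q|$ is monotone,
\[
|\zeta|\le N^{3/2},\qquad\dv\zeta\ge0,\qquad\zeta\cdot\nabla r_{ij}\ge2 .
\]

\subsection*{Bounds for Example~\ref{ex:riesz}}
Let $V=\sum r_{ij}^{-b}$, $\Sigma=\sum r_{ij}^{-b-1}$ and $q=(b+2)/(b+1)<2$. Then $\sum r_{ij}^{-b-2}\le\Sigma^q$, $V\le N^2+\Sigma^q$ and $-\zeta\cdot\nabla V\ge2b\Sigma$. As $x\cdot\nabla V=-bV$, we obtain
\[
|\nabla U|^2\ge|x|^2+4b^2N^{-3}\Sigma^2-2b(N^2+\Sigma^q),\qquad|\nabla^2U|_1\le Nk+C_{b,k}\Sigma^q .
\]
Maximizing over $\Sigma$ gives $|\nabla^2U|_1-\frac12|\nabla U|^2\le C_{b,k}N^{3+6/b}$. Also $|\nabla U|\to\infty$ as $U\to\infty$, so the Poincar\'e inequality holds.

\subsection*{Bounds for Example~\ref{ex:log}}
Take $a=(1+\sum r_{ij}^{-2})^{-1}$. Condition (i) of Theorem~\ref{thm:weight} holds with $K=2\max\{1,\beta\}$. Condition (ii) holds with $\varrho=\sqrt{1+|x|^2}-\log a$. For (iii), let
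\[
X=\sqrt a\,\Big((N^{3/2}+1)\frac{x}{\sqrt{1+|x|^2}}-\zeta\Big).
\]
Then $|X|^2\le Ca$. Using $\zeta\cdot\nabla a\ge0$ and $|x\cdot\nabla\sqrt a|\le\sqrt a$, we find
\[
\nabla^*X\ge\sqrt a\,\Big(|x|+2\beta\sum r_{ij}^{-1}-C\Big).
\]
Since $a^{-1/2}\le1+\sum r_{ij}^{-1}$, we have $\nabla^*X\ge\beta$ outside a smooth connected domain $\Omega$ with compact closure in $\OO$. By \eqref{eq:ibp},
\[
\int\phi^2d\nu\le C\int a|\nabla\phi|^2d\nu+C\int_\Omega\phi^2d\nu
\]
for $\phi\in C_c^\infty(\OO)$. The cutoffs $\chi(\varrho/j)$ extend this to $\phi$ minus any constant. Subtracting the mean of $\phi$ over $\Omega$ and applying the Poincar\'e inequality on $\Omega$ gives (iii).

\end{document}
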